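# The Complexity of 2-Opt: Local Optima and Improving Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** The 2-Opt heuristic for the traveling salesman problem replaces two edges of a tour by two others for as long as this shortens the tour. Whether finding a 2-optimal tour is PLS-complete is a question as old as the class PLS. We prove that it is, even for metric instances. The same follows for $k$-Opt for every $k\ge2$, where the best earlier bound known to us was $k\ge15$. We also show that 2-Opt can need exponentially many steps under every pivoting rule, and that finding a 2-optimal tour reachable from a given tour is PSPACE-complete. All three results come from an expressibility theorem: tours can faithfully express the configurations of a machine with two stacks, in such a way that every other tour has an improving exchange.

## 1. Introduction

In 1988, Johnson, Papadimitriou and Yannakakis [11] defined the class PLS in order to study how hard it is to find a local optimum. The traveling salesman problem was one of their motivating examples. Its standard neighborhood, $k$-Opt, replaces at most $k$ edges of a tour. The case $k=2$ goes back to Flood [6] and Croes [2].

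Krentel [12] showed that $k$-Opt is PLS-complete for a very large constant $k$. Papadimitriou [16] did the same for a version of the Lin–Kernighan neighborhood. Heimann, Hoang and Hougardy lowered the constant to 17 and then to 15 [8, 10]. The cases used in practice, $k=2$ and $k=3$, are long-standing open problems; see the surveys [14, 17].

The length of improving paths has a similar history. For particular choices of moves, exponentially long paths have been known for decades [13, 1, 4]. Heimann, Hoang and Hougardy [8, 9] constructed, for every $k\ge3$, tours from which *all* improving paths to a local optimum are exponentially long. They left $k=2$ open. These are the strongest results we know of, although we have not been able to check all work on $k$-Opt from 2026.

Our first main result is that 2-Opt is PLS-complete. Our second is that it needs exponentially many steps in the worst case, whatever the pivoting rule, and that predicting its outcome is PSPACE-complete.

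The method has a parallel in the work of Gopalan, Kolaitis, Maneva and Papadimitriou [7] on the connectivity of Boolean satisfiability. They observed that a gadget with the right set of solutions may still have the wrong moves. Their remedy, *faithful expressibility*, asks that the witnesses of each solution be connected and that neighboring solutions share a witness. We borrow their term, as our construction has a weighted form of this property. Some edges of a tour describe a configuration, and the rest serve as a witness. Every witness can be changed by improving exchanges into a standard one, which all configurations share.

Two further devices resemble the machine simulation in [7]. A cell may hold two symbols during a transition, and the machine is designed to behave correctly from every configuration, reachable or not. We also use two familiar tools for tours: geometrically graded penalties on unwanted edges, as in [16, 8], and the uncrossing of edges between points in convex position [6].

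## 2. Basic Concepts and Statements of Results

An instance of the traveling salesman problem is a complete graph with symmetric integer distances. A *tour* is a Hamiltonian cycle. Give a tour either of its two directions, and take two disjoint edges $x\to y$ and $u\to z$. Their *exchange* replaces them by $xu$ and $yz$. This gives a tour, and the other way of reconnecting does not. Hence two tours are related by an exchange exactly when they differ in two edges.

A tour is *$k$-optimal* if no shorter tour differs from it in at most $k$ edges. The problem TSP/$k$-Opt asks for such a tour, and it lies in PLS for fixed $k$. A PLS-reduction maps instances to instances, and maps every local optimum of the new instance back to a local optimum of the old one, both in polynomial time.

We reduce from Max-Cut/Flip. Its input is a graph with nonnegative integer edge weights. The task is to find an assignment $x\in\{0,1\}^V$ whose cut cannot be increased by flipping one vertex. We use the following results.

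**Theorem 2.1.**

1. (Elsässer and Tscheuschner [3].) Max-Cut/Flip is PLS-complete on graphs of maximum degree five.
2. (Monien and Tscheuschner [15].) On graphs of maximum degree four, there are assignments from which every improving path to a local optimum has exponential length. On these graphs it is PSPACE-complete to find a local optimum reachable from a given assignment by improving flips.

The reduction passes through an intermediate problem.

**Definition 2.2.** A *stack system* consists of:

1. *cells* $1,\dots,N$, each with its own set of at least three *letters*;
2. two *roots* $L$ and $R$;
3. an acyclic digraph on the letters and roots, in which no arc enters a root or joins two letters of one cell;
4. a set of *contacts*, which are unordered pairs of letters or roots, other than $\{L,R\}$;
5. an integer cost $f(a)$ for each letter and $g(a,b)$ for each contact.

A *configuration* is a pair of disjoint directed paths, called *stacks*, that start at $L$ and at $R$. Their last vertices, the *tops*, must form a contact. Every cell must have exactly one letter on the stacks, except that one cell may have two if these are the two tops. The configuration is *doubled* in that case and *plain* otherwise. Its cost is the cost of its contact plus the costs of its letters.

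There are three kinds of *moves* between configurations. A *push* adds a letter to one stack, and a *pop* removes a top letter. A *transfer* takes a final segment of one stack and appends it, in the same order, to the other.

**Definition 2.3.** A stack system is *grounded* if each cell $k$ has a designated *base letter* $d_k$ such that the following hold.

- **(G1)** The arcs that meet base letters are exactly those of the path $R\to d_N\to\dots\to d_1$.
- **(G2)** The pair $\{L,d_1\}$ is a contact. If $\{a,d_k\}$ is a contact, then $a$ is not a base letter, and every path from a root to $a$ starts at $L$ and uses exactly the cells $1,\dots,k-1$ or exactly the cells $1,\dots,k$.

**Theorem 2.4 (Expressibility Theorem).** From a grounded stack system one can construct in polynomial time a metric instance and an injective map $\tau$ from configurations to tours. The map and its inverse are computable in polynomial time, and:

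1. the length of $\tau(K)$ is the cost of $K$ plus a constant;
2. if $K$ and $K'$ differ by a move, then $\tau(K)$ and $\tau(K')$ differ by an exchange;
3. every tour outside the image of $\tau$ has an improving exchange;
4. no improving exchange leaves the image of $\tau$.

From it we obtain the two main results.

**Theorem 2.5.** For every fixed $k\ge2$, TSP/$k$-Opt is PLS-complete, even on metric instances.

**Theorem 2.6.** There is an infinite family of metric instances with initial tours from which every sequence of improving exchanges to a 2-optimal tour has length $2^{n^{\Omega(1)}}$, where $n$ is the number of cities. It is PSPACE-complete to find a 2-optimal tour reachable from a given tour by improving exchanges.

| Neighborhood | PLS-complete | Exponential for every pivoting rule |
|---|---|---|
| $k\ge15$ | [12, 8, 10] | [8] |
| $3\le k\le14$ | Theorem 2.5 | [8, 9] |
| $k=2$ | Theorem 2.5 | Theorem 2.6 |

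Section 3 proves the Expressibility Theorem. Section 4 constructs hard stack systems and derives the main results.

## 3. From Stack Systems to Tours

### 3.1. The faithful expression

Each letter $a$ has four cities: a *foot* $s_a$, a *head* $h_a$, and two *ports* $S_a$ and $H_a$. The roots have only heads, $h_L$ and $h_R$. Heads and feet are called *terminals*. The two terminals of a letter are *mates*, and $\bar x$ denotes the mate of $x$. We write $P(s_a)=S_a$ and $P(h_a)=H_a$.

The edges $s_aS_a$, $h_aH_a$ and $h_Lh_R$ are called *bonds*. They form a perfect matching. The cities of one cell form a *cluster*, and $\{h_L,h_R\}$ is one more cluster.

The following pairs of terminals are *legal*:

- $s_ah_a$ for a letter $a$, called an *idle* pair;
- $h_as_b$ for an arc $a\to b$;
- $h_ah_b$ for a contact $\{a,b\}$.

Number the $m$ letters of a cell cyclically, and place its ports on a circle in the order $H_1,S_1,\dots,H_m,S_m$. The *standard pairs* of the cell are $S_iH_{i+1}$, with indices modulo $m$. These pairs are the witness that all configurations share.

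For a configuration $K$, let $\tau(K)$ consist of all bonds, all standard pairs, the legal pairs of the arcs and the contact of $K$, and the idle pairs of the letters not in $K$.

To see that this is a tour, note that the bonds, standard pairs and idle pairs of a cell form a cycle through its cluster. If $K$ uses one letter $a$ of the cell, this cycle is opened into a path from $s_a$ to $h_a$. If $K$ uses two letters $a,b$, it is cut into a path from $s_a$ to $h_b$ and a path from $h_a$ to $s_b$, and the edge $h_bh_a$ joins the two. The stacks and the bond $h_Lh_R$ then link all clusters into one cycle.

Each move changes exactly two edges. Suppose the tops are $p$ and $t$.

- Pushing $e$ onto $p$ replaces $h_ph_t,\ s_eh_e$ by $h_ps_e,\ h_eh_t$. A pop is the reverse.
- Transferring the segment $a\cdots t$ from above $q$ onto $p$ replaces $h_ph_t,\ h_qs_a$ by $h_ps_a,\ h_qh_t$.

This proves part 2 of Theorem 2.4.

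### 3.2. The distances

A terminal of a non-base letter is called *guarded*. List the non-base letters as $a_1,\dots,a_r$ in topological order, and put
$$\omega(h_{a_i})=3^i,\qquad \omega(s_{a_i})=3^{2r+1-i}.$$
Along arcs, the weights of heads increase and the weights of feet decrease. Every foot outweighs every head. Therefore:

$(*)$ If $x\ne z$ are guarded and $\bar xz$ is legal, then $\omega(x)\ge3\omega(z)$.

We define eight integer costs on edges. All of them vanish on bonds. On the other edges they are as follows, where the payments of the two endpoints are added.

- $c_1$ is always 1.
- $c_2$ is 1 between different clusters and 0 within a cluster.
- In $c_3$, a guarded endpoint $x$ pays 0 if the edge is legal, $\omega(x)$ if the other endpoint is $P(\bar x)$, and $2\omega(x)$ otherwise.
- In $c_4$, a port pays if the other endpoint lies outside its cluster. It pays 1 if it is $S_d$ for a base letter $d$, 2 if it is $H_d$ for a base letter $d$, and 3 otherwise.
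- In $c_5$, a base terminal $x$ pays 1 if the other endpoint is $P(\bar x)$, and 2 if it is any other port.
- Put $x_0=h_L$ and $x_j=s_{d_j}$. In $c_6$, an endpoint $x_j$ with $j<N$ pays 0 if the edge is legal, $3^{N-j}$ if the other endpoint is $x_{j+1}$, and $2\cdot3^{N-j}$ otherwise.
- $c_7$ is $\ell(2m-\ell)$ between two ports that lie $\ell$ steps apart on the same circle of $2m$ ports.
- $c_8$ is $f(b)$ on $h_as_b$ for an arc $a\to b$, and $g(a,b)$ on $h_ah_b$ for a contact $\{a,b\}$.

All unspecified values are 0. Let $M$ bound their absolute values, put $B=4M+1$, and take the distance
$$\Lambda+\sum_{i=1}^8B^{8-i}c_i .$$
Here $\Lambda$ is chosen so large that all distances are positive and within a factor of two of each other. The instance is then metric, and its numbers have polynomially many bits.

An exchange changes the total of each $c_i$ by at most $4M$. So it is improving exactly when it decreases $(c_1,\dots,c_8)$ lexicographically. Call a tour *settled* if no exchange decreases $(c_1,\dots,c_7)$ lexicographically.

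### 3.3. Proof of the Expressibility Theorem

**Lemma 3.1.** Every settled tour is $\tau(K)$ for some configuration $K$.

*Proof.* Fix a settled tour. The first four steps determine how it meets each cluster, the fifth recovers a configuration, and the sixth shows that the witness is the standard one.

**Step 1.** *The tour contains every bond and visits every cluster in one piece.*

If a bond $xu$ is missing, exchange the edges leaving $x$ and $u$. They are disjoint and neither is a bond, so $c_1$ decreases. Hence all bonds are present.

Each city now has one tour edge that is not a bond. We call the other endpoint of that edge its *partner*. Distinct partner edges are disjoint, so any two can be exchanged, and this leaves $c_1$ unchanged.

If the tour leaves a cluster twice, exchanging the two leaving edges decreases $c_2$. So each cluster has exactly two *ends*, that is, cities whose partners lie outside it.

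**Step 2.** *Every guarded terminal forms a legal pair with its partner.*

Suppose a guarded terminal $x$ has a partner $y$ with $xy$ illegal. Direct the tour so that $x\to y$. Exactly one city $u$ of the bond $\bar xP(\bar x)$ is followed by its partner, say $z$. Exchange $xy,uz$ for $xu,yz$. Since $x$ and $u$ lie in one cluster, $c_2$ does not increase.

Consider $c_3$. If $y$ is guarded, it already paid the maximum.

- If $u=\bar x$, then $x$ saves at least $\omega(x)$, and $u$ now pays nothing. The payment of $z$ can rise only if $z$ is guarded and $\bar xz$ was legal. In that case it rises by at most $2\omega(z)$, which is less than $\omega(x)$ by $(*)$.
- If $u=P(\bar x)$, then $y\ne u$, because $y$ is preceded by its partner. So $x$ saves $\omega(x)$. Since $z\ne x$, the city $z$ already paid the maximum if it is guarded.

In both cases $c_3$ decreases, a contradiction.

**Step 3.** *No end is a port.*

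Suppose that a cluster $X$, with base letter $d$, has a port as an end. We first find $x\in\{s_d,h_d\}$ whose partner lies in $X$ and is not guarded.

By (G1) and Step 2, the partner of $s_d$ is not guarded. So we take $x=s_d$, unless $s_d$ is an end. If it is, we take $x=h_d$. Both ends are then accounted for, so the partner of $h_d$ lies in $X$. Were this partner guarded, it would be a head $h_a$. The foot $s_a$ would then be paired along an arc, which would make it a third end.

Let $Q=P(x)$ if $P(x)$ is an end, and otherwise let $Q$ be any port that is an end of $X$. Let $p$ be its partner, and direct the tour so that $p\to Q$. One city $u$ of the bond $xP(x)$ is followed by its partner $y$. If $Q=P(x)$, then $u=x$. In all cases $y\in X$, and neither $p$ nor $y$ is guarded.

Exchange $pQ,uy$ for $pu,Qy$. This preserves $c_2$ and $c_3$, and makes $u$ an end in place of $Q$. If $u=x$, then $c_4$ decreases. If $u=S_d$, it decreases because every other port of $X$ pays more. If $u=H_d$, then $s_d$ is an end, so $S_d$ is not, since the cluster consists of more than one bond. Thus $Q$ paid 3, and $c_4$ decreases again.

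**Step 4.** *Ports are paired with ports.*

By Steps 2 and 3, the partner of a port is a port or a base terminal of the same cluster. A cluster has an even number of ports. So if one base terminal $x$ is paired with a port, then $\bar x$ is too.

Apply the exchange of Step 2 to $x$. It involves only ports and base terminals of this cluster, so it preserves $c_2,c_3,c_4$. It either pairs $x$ with $\bar x$, or moves $x$ from another port to $P(\bar x)$. The second new edge joins two ports. Hence $c_5$ decreases.

**Step 5.** *The terminals are paired as in $\tau(K)$ for some $K$.*

All pairs of terminals within a cluster are now legal. Call a letter *active* if its terminals are not partners. The foot of an active letter is an end. Its head is an end or is paired with another head of the same cluster. So a cell has either one active letter, whose terminals are the ends, or two active letters, whose heads are paired and whose feet are the ends.

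The foot of an active non-base letter is paired with the head of a predecessor. By (G1), that predecessor is a root or another active non-base letter. Since the digraph is acyclic, the active non-base letters form two paths $\Pi_L$ and $\Pi_R$ from the roots. Either path may consist of its root alone. The last letter of a nontrivial path has its head paired along a contact.

If the last heads of $\Pi_L$ and $\Pi_R$ are partners, then the two paths close the tour. They therefore cover all cells and form a configuration.

Otherwise each nontrivial path ends in a contact with a base letter. By (G2), $\Pi_R$ is trivial. If $\Pi_L$ is also trivial, put $k=0$. If not, let $d_k$ be the base letter in contact with it. Direct the tour from $h_R$ to $h_L$. It passes through the cells $1,\dots,k$ and arrives at $x_k$. In every later cell only the base letter is active.

Suppose there is a $j$ with $k\le j<N$ such that $x_j$ is not paired with $h_{d_{j+1}}$, and take the least one. Let $x_j\to y$. This edge is illegal by (G1) and (G2). Let $u\to z$ be the edge that leaves cell $j+1$, and exchange the two edges. Their endpoints are base terminals or root heads, and all are ends, so $c_2,\dots,c_5$ do not increase.

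Here $u$ is $h_{d_{j+1}}$ or $x_{j+1}$, and it is the former if $y=x_{j+1}$. So $x_j$ saves at least $3^{N-j}$ in $c_6$. Only cities $x_i$ with $i>j$ can lose, and
$$\sum_{j<i<N}2\cdot3^{N-i}<3^{N-j}.$$
Hence no such $j$ exists. The cells $k+1,\dots,N$ follow in order, and the tour then returns to $h_R$. Thus $\Pi_L$ and the active base letters form a configuration.

**Step 6.** *The port pairs are standard.*

An exchange of two port pairs in one cluster preserves $c_1,\dots,c_6$. Suppose two such pairs cross on the circle, and let $\alpha,\beta,\gamma,\delta$ be the consecutive gaps between their four ports. The two other pairings of these ports are cheaper in $c_7$ by $2\beta\delta$ and by $2\alpha\gamma$. One of them results from the exchange. So no two pairs cross.

Each pair therefore has an even number of ports on either side. It follows that the pairs are $S_iH_{\sigma(i)}$ for a permutation $\sigma$ of the letters of the cell. The letters cyclically strictly between $i$ and $\sigma(i)$ form a union of cycles of $\sigma$. Consequently, if $\sigma$ has one cycle, the pairs are standard. If it has two, each cycle is a cyclic interval of letters, taken in order.

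With one active letter $a$, the tour runs from $s_a$ to $h_a$ by following $\sigma$. It covers the cluster, so $\sigma$ has one cycle.

With two active letters $a,b$, direct the tour from $s_a$ to $s_b$. It follows $\sigma$ until it reaches the edge $h_ah_b$, and follows $\sigma^{-1}$ afterwards. So every cycle of $\sigma$ contains $a$ or $b$. Suppose there are two cycles, say the intervals $[1,i]\ni a$ and $[i+1,m]\ni b$ after renumbering cyclically. Then the tour contains $S_i\to H_1$ and $H_{i+1}\to S_m$. Their exchange yields $S_iH_{i+1}$ and $H_1S_m$. Both new pairs have the least possible cost $2m-1$. Since $m\ge3$, one of the old pairs costs more. So $c_7$ decreases, a contradiction. ∎

Lemma 3.1 gives part 3 of Theorem 2.4. All tours $\tau(K)$ have the same values of $c_1$, $c_2$ and $c_7$, and on them $c_3,\dots,c_6$ vanish. The value of $c_8$ on $\tau(K)$ is the cost of $K$. This gives part 1.

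A tour that minimizes $(c_1,\dots,c_7)$ lexicographically is settled. Hence the minimizers are exactly the tours $\tau(K)$. An improving exchange cannot increase this vector, which gives part 4. ∎

## 4. Hardness Results for Stack Systems

Fix a weighted graph $G=(V,E)$ of maximum degree five, with no isolated vertices. Write $N[v]$ for the closed neighborhood of $v$.

We read the two stacks as the two halves of a tape, which a machine sweeps back and forth. The machine finds an improving flip, carries it out, and starts again. Each letter sees only a bounded part of the assignment. Distant letters are kept consistent by the fact that a cell cannot occur twice.

### 4.1. Assignments as arrangements of cells

A *dart* is an ordered pair $\alpha=(u,v)$ of adjacent vertices. Each dart has two cells, $\alpha^0$ and $\alpha^1$. It also has two *slots*: a source slot owned by $u$ and a target slot owned by $v$. Number the slots $1,\dots,N$, where $N=4|E|$, so that the slots of each vertex are consecutive.

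The *layout* of an assignment $x$ puts $\alpha^{x_u}$ in the source slot of $\alpha=(u,v)$ and $\alpha^{1-x_u}$ in its target slot. Number the cells by their slots in the layout of the zero assignment.

Let $D_i$ be the union of the closed neighborhoods of the owners of the slots $i-1,i,i+1$ that exist. Then $|D_i|\le18$. A *record* at position $i$ is an assignment to $D_i$. It determines which cell the layout puts in each of these slots. Two partial assignments *agree* if they coincide wherever both are defined.

**Lemma 4.1.** Let $\rho_1,\dots,\rho_N$ be records such that consecutive ones agree. Suppose that the cells which the $\rho_i$ put in their own slots $i$ are distinct. Then all $\rho_i$ are restrictions of one assignment $x$.

*Proof.* The records at the slots of $v$, and at the positions next to them, coincide on $N[v]$. Call this common restriction the view of $v$, and let $x_v$ be its value at $v$. For a dart $\alpha=(u,v)$, the source slot holds $\alpha^{x_u}$. The target slot holds $\alpha^{1-y}$, where $y$ is the value of $u$ in the view of $v$. These cells differ, so $y=x_u$. Thus all views agree with $x$, and every record is a union of views. ∎

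A *flip* $\lambda$ is a vertex $v$ together with an assignment to $N[v]$ under which flipping $v$ increases the cut. There are $O(|V|)$ flips. Let $z(\lambda)$ be the first slot of $v$.

Flipping $v$ interchanges the contents of the two slots of every dart leaving $v$. We treat these darts one after another. For a dart with slots $l<l'$, we apply the adjacent swaps
$$(l,l+1),\dots,(l'-1,l'),\ (l'-2,l'-1),\dots,(l,l+1).$$
This gives a *schedule* of $n_v=O(N)$ swaps. Throughout the schedule, the content of a slot of any other dart stays within one position of that slot. Put $J(\lambda)=4+2n_v\ge6$.

### 4.2. Letters, arcs and contacts

**Main letters.** A main letter $(j,i,\rho,\lambda)$ has a *phase* $j$, a position $i$, a record $\rho$ at $i$, and a *label* $\lambda$. The allowed combinations are these.

| Phase | Requirement | Purpose |
|---|---|---|
| $1,2$ | $\rho=0$ and $\lambda=\bot$ | starting |
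| $3$ | $\lambda=\bot$ | holding an assignment |
| $4$ | $\lambda=\bot$, or a flip with $z(\lambda)\le i$ | searching |
| $5,\dots,J(\lambda)$ | $\lambda$ is a flip that agrees with $\rho$ | rearranging |

In phases 1 to 4, the cell of the letter is the one that $\rho$ puts in slot $i$. In a phase $j\ge5$, it is the cell at position $i$ after the first $\lfloor(j-4)/2\rfloor$ swaps of the schedule. This cell is determined by $\lambda$ if it belongs to a dart leaving the vertex of $\lambda$, and by $\rho$ otherwise.

Suppose $j\ge5$ is odd and the next swap is $(i,i+1)$. A letter of that phase and label at position $i$ is called a *leader*, and one at position $i+1$ a *follower*. A leader has one extra field, which names a follower of the same phase and label whose record agrees with its own.

**Arcs.** Here and below, we omit any arc that would join two letters of one cell.

Letters of even phase belong on the left stack, and their arcs lead from $L$ through positions $1,2,\dots,N$. Letters of odd phase belong on the right stack, and their arcs lead from $R$ through positions $N,N-1,\dots,1$. An arc between main letters requires equal phases, agreeing records and equal labels, with two modifications.

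- The only possible predecessor of a leader is the follower that it names.
- In phase 4, a letter inherits the label of its predecessor if that label is not $\bot$. The root counts as having label $\bot$. Otherwise, the label is the flip shown by $\rho$ if $i$ is the first slot of a vertex whose flip is improving under $\rho$, and is $\bot$ if not.

Thus a label in phase 4 is the first improving flip seen so far.

**Rewriting.** A letter $t=(j,i,\rho,\mu)$ *rewrites to* a letter $e=(j',i,\rho',\lambda)$ in the following cases.

- If $j\le3$: $j'=j+1$ and $\rho'=\rho$.
- If $j=4$: $j'=5$ and $\rho'=\rho$. In addition, $\mu=\lambda$ if $z(\lambda)\le i$, and $\mu=\bot$ otherwise.
- If $5\le j<J(\mu)$: $j'=j+1$, $\rho'=\rho$ and $\lambda=\mu$.
- If $j=J(\mu)$: $j'=3$, and $\rho'$ is $\rho$ with the vertex of $\mu$ flipped, if that vertex lies in $D_i$.

Unless $t$ is a leader or a follower, $t$ and $e$ lie in the same cell. In the last case this holds because the completed schedule produces the layout of the flipped assignment.

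**Contacts.** There are three kinds of *main contacts*.

- **(C1)** $\{t,e\}$, where $t$ rewrites to $e$ and $t$ is neither a leader nor a follower.
- **(C2)** $\{u,e\}$, where $u$ is a letter with an arc $u\to t$, and $t$ rewrites to $e$ and is not a leader.
- **(C3)** $\{L,e\}$ with $e$ of odd phase at position 1, and $\{R,e\}$ with $e$ of even phase at position $N$.

**Detours.** Let $a$ be a leader and $b$ its named follower. They rewrite to unique letters $a'$ and $b'$. Because of the swap, $a'$ lies in the cell of $b$, and $b'$ in the cell of $a$.

For each leader $a$ we add two new letters: $\hat a$ in the cell of $a$, and $\hat b$ in the cell of $b$. Let $p$ range over the predecessors of $a'$, and $q$ over those of $b$. We add the arcs $p\to\hat a$, $q\to\hat a$ and $\hat a\to\hat b$.

We also add the contacts that occur in the eight inner terms of the following sequence. The bar separates the stacks, and the two tops stand next to it.
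$$\begin{aligned}
p\mid a\,b\,q
&\ \Rightarrow\ p\,\hat a\mid a\,b\,q
\ \Rightarrow\ p\,\hat a\mid b\,q
\ \Rightarrow\ p\,\hat a\,\hat b\mid b\,q\\
&\ \Rightarrow\ p\,\hat a\,\hat b\mid q
\ \Rightarrow\ p\mid\hat b\,\hat a\,q
\ \Rightarrow\ p\,a'\mid\hat b\,\hat a\,q\\
&\ \Rightarrow\ p\,a'\mid\hat a\,q
\ \Rightarrow\ p\,a'\,b'\mid\hat a\,q
\ \Rightarrow\ p\,a'\,b'\mid q .
\end{aligned}\tag{1}$$
The fifth move is a transfer. The others are pushes and pops.

The system has polynomial size, and its digraph is acyclic. Every cell has letters in phases 1, 2 and 3. Take the letters of phase 1 as base letters. Then (G1) is immediate. A base letter $d_k$ is in contact only with the phase-2 letters at positions $k-1$ and $k$, and with $L$ if $k=1$. So (G2) holds, and the system is grounded.

### 4.3. Successors and costs

A configuration is *final* if its tops are $R$ and a letter of phase 4 with label $\bot$. By Lemma 4.1, its records then describe an assignment $x$. All its labels are $\bot$, so $x$ is a local optimum of Max-Cut/Flip.

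We now give every other configuration a *successor*, one move away.

*Contact (C1).* Pop the old letter $t$. The resulting pair of tops is of type (C2) or (C3).

*Contact (C2) or (C3).* One top is the next letter to be rewritten: it is $u$ in (C2), and the only letter in (C3). Call it $u$, and call the other top $p$. We claim that there is exactly one letter $u'$ such that $u$ rewrites to $u'$ and $p\to u'$ is an arc.

The phase and record of $u'$ are determined by $u$. Its label and any extra field are determined by $u$ and $p$. If $p$ is a letter, its record agrees with that of $u'$, since both arise from agreeing records by the same operation. Their cells differ because the configuration is plain. Only the passage from phase 4 to phase 5 needs a further check.

In that passage, let $u$ have position $i$. Let $\lambda$ be the label of $p$, or the label of $u$ if $p=R$. The rewriting rule at position $i+1$ and the arc rule for phase 4 show that $u$ has label $\lambda$ if $z(\lambda)\le i$, and label $\bot$ otherwise. This is what the rewriting rule at position $i$ requires.

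It remains to see that the record of $u$ agrees with $\lambda$. No swaps have taken place in phases 4 and 5, so by Lemma 4.1 all records come from one assignment $x$. If $z(\lambda)\le i$, then $\lambda$ was read from the record at $z(\lambda)$. If $z(\lambda)>i$, that record belongs to a phase-5 letter with label $\lambda$. In both cases $x$ agrees with $\lambda$. This proves the claim.

If $u$ is a leader, the successor is given by the first move of (1). Otherwise it is given by pushing $u'$ onto $p$. Here $u$ cannot be a follower: (C2) excludes this, and a follower is never at position 1.

*Contact of a detour.* Such a contact contains one hatted letter, which determines $a$ and $b$. The other top is a main letter or a root, which determines the sides. The arcs then force the configuration to have the form shown in (1). The only exception is the last inner term, where the letter below $b'$ may be any predecessor of $b'$. In every case the next move of (1) is available, and it defines the successor.

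A *sweep* starts at a contact (C3) and continues until just before the next one. It is *closing* if it rewrites phase $J(\lambda)$ to phase 3.

**Lemma 4.2.** Costs can be chosen in polynomial time so that every non-final configuration costs more than its successor.

*Proof.* A contact determines the phase $j'$ that its sweep writes; for a final configuration take $j'=5$. It also determines the number $r\le2N+5$ of moves since the start of the sweep. Define the *time* $T=20Nj'+r$. Time increases at every successor step, except at the step that arrives at the start of a closing sweep. Let $C$ exceed all values of $T$.

If $i$ is the first slot of a vertex, let $\varphi_i(\rho)$ be $-C$ times the weight of the edges at that vertex that are cut by $\rho$. For other $i$, let $\varphi_i=0$.

For a configuration put $F=\sum_i\varphi_i(\rho_i)$, where $\rho_i$ is the record at position $i$. If two main letters have that position, use the newer one. If a detour leaves the position without a main letter, use the record of $a$ or $b$, as appropriate. Successor steps preserve $F$, except for the pushes of a closing sweep.

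In a closing sweep with label $\lambda$, the push at position $i$ changes $F$ by an amount $\delta_i(\lambda)$. This amount depends only on $i$ and $\lambda$, because only edges at the flipped vertex change status, and the old record agrees with $\lambda$. Each edge is counted at both endpoints and the flip is improving, so
$$\sum_i\delta_i(\lambda)\le-2C .$$

During a closing sweep, let $\Delta$ be the sum of $\delta_i(\lambda)$ over the positions not yet rewritten. At all other times let $\Delta=0$. Then $F+\Delta$ is preserved by every successor step, except that it drops by at least $2C$ on arrival at the start of a closing sweep. Hence
$$\Phi=F+\Delta-T$$
decreases at every successor step.

Give a main letter the cost $\varphi_i(\rho)$ and a hatted letter the cost 0. The difference between $\Phi$ and the total cost of the letters consists of $\Delta-T$ and of corrections for doubled or missing positions. The contact determines all of these. Take this difference as the cost of the contact. Then every configuration has cost $\Phi$. ∎

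### 4.4. Proofs of the main results

*Proof of Theorem 2.5.* Apply Theorem 2.4 to the system above. A $k$-optimal tour is 2-optimal, so it equals $\tau(K)$ for some $K$. If $K$ were not final, its successor would give an improving exchange, by Lemma 4.2 and parts 1 and 2 of Theorem 2.4. So $K$ is final, and a locally optimal cut can be read from its records. This is a PLS-reduction from the problem in Theorem 2.1(1). ∎

For Theorem 2.6 we must also rule out shortcuts.

**Lemma 4.3.** If an exchange improves $\tau(K)$, it leads to $\tau(K')$, where $K'$ is the successor of $K$.

*Proof.* By part 4 of Theorem 2.4, the exchange leads to some tour $\tau(K')$. It therefore changes two pairs of terminals. Each of the two tours has exactly one pair of heads apart from the bond $h_Lh_R$.

Suppose this pair is unchanged. Then $K$ and $K'$ have the same contact, hence the same number of letters and of idle pairs. If a removed pair were idle, neither added pair would be idle, and the number of idle pairs would drop. By symmetry, no added pair is idle either. So $K$ and $K'$ use the same letters. Their phases and positions, together with the contact, determine the stacks. This gives $K=K'$, which is impossible.

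So the exchange replaces $h_1h_2,\ h_3s$ by $h_1s,\ h_2h_3$, for three heads and a foot $s$. It is a push if $h_3s$ is idle, a pop if $h_1s$ is idle, and a transfer otherwise.

Every move of our system is a successor step or the reverse of one. Indeed, main letters cannot change stacks, and the arcs into hatted letters permit only the transfer in (1) and its reverse. Every push or pop has a doubled configuration on one side. Popping the older top of that configuration gives its successor. If popping the newer top gives a configuration, then the successor step from there restores that top, by (1) or by the uniqueness of $u'$ in Section 4.3.

The reverse of a successor step increases the cost. Hence $K'$ is the successor of $K$. ∎

*Proof of Theorem 2.6.* For an assignment $x$, let $K_x$ have only the root on its left stack, and the phase-3 letters with the records of $x$ on its right stack. If $x$ is locally optimal, the successors of $K_x$ lead to a final configuration that describes $x$. Otherwise they lead to $K_{x'}$, where $x'$ results from the first improving flip in the order of the slots.

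By Lemma 4.3, every run of 2-Opt from $\tau(K_x)$ follows this sequence. It makes at least one exchange per flip, and it ends at a tour that describes a local optimum reachable from $x$. The number of cities is polynomial in $|V|$, so both lower bounds follow from Theorem 2.1(2). Running 2-Opt takes polynomial space, which gives membership in PSPACE. ∎

## 5. Discussion and Open Problems

The proof of Theorem 2.5 uses only that local optima are 2-optimal. It therefore applies to every neighborhood for tours that can be searched in polynomial time and contains all exchanges of two edges.

Large distances cannot be avoided, since 2-Opt terminates in polynomial time when the distances are polynomially bounded integers. Our instances are metric, but we have no embedding of them in a space of fixed dimension. The main remaining question is whether 2-Opt is PLS-complete for points in the plane, for example under the Manhattan distance. It would also be interesting to improve the bound of Theorem 2.6 to $2^{\Omega(n)}$.

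Finally, the Expressibility Theorem does not depend on Max-Cut. Stack systems may also be a useful starting point for other local search problems on permutations, in the way that Max-Cut/Flip [5] has been for problems on assignments.
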